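# Transforming Borel sets into Salem sets by twice differentiable diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We investigate how far the Fourier dimension of a Borel set $E\subset\mathbb R^n$ can be raised by a diffeomorphism of prescribed smoothness. We show that every Borel set, in every dimension, is mapped onto a Salem set by a $C^2$ diffeomorphism arbitrarily close to the identity. For diffeomorphisms of class $C^\alpha$, $\alpha>2$, we obtain Fourier dimension at least $(2/\alpha)\dim_HE$, and we prove that the factor $2/\alpha$ is best possible, already on the line. The previously known factor was $1/\alpha$, for $n=1$. Consequences include $C^2$ Salem submanifolds of every dimension and codimension. The proofs rest on a variance bound adapted from the statistics of kinetic diffusions, combined with a Bernstein inequality at every scale.

## 1 Introduction

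The Fourier dimension $\dim_FE$ of a set $E\subset\mathbb R^n$ is the supremum of all $t\in[0,n]$ for which some probability measure $\nu$ with compact support in $E$ satisfies
$$|\hat\nu(\xi)|\lesssim|\xi|^{-t/2},\qquad \hat\nu(\xi):=\int e^{i\xi\cdot y}\,\nu(dy).$$
It never exceeds the Hausdorff dimension $\dim_HE$, and $E$ is a *Salem set* if the two agree; see [15] for background. Many examples are random. After Salem's original construction [19], Kahane [8] showed that images of a given set under Brownian and fractional Brownian motion are Salem sets. These maps are nowhere differentiable and in general change the Hausdorff dimension.

Diffeomorphisms preserve the Hausdorff dimension but not the Fourier dimension. For instance, a segment in the plane has Fourier dimension zero, whereas a circular arc is a Salem set. This raises the question studied here: *for which $\alpha$ is every Borel set $C^\alpha$-diffeomorphic to a Salem set, and how much Fourier dimension can be guaranteed for larger $\alpha$?*

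The behaviour of Fourier transforms under differentiable maps was studied by Kaufman [10]. Nonlinear images of certain self-similar measures have some polynomial decay [11, 18], and Bluhm's random perturbations [1] turn certain Cantor sets into Salem sets. For arbitrary sets, the strongest result we know of is due to Ekström [4]. He proved that every Borel set $E\subset\mathbb R$ has a $C^\alpha$-diffeomorphic image of Fourier dimension at least $\alpha^{-1}\dim_HE$. This yields Salem sets for $\alpha=1$ only. To our knowledge, it has remained open whether the statement extends to $n\ge2$, whether any smoothness beyond $C^1$ is compatible with the Salem property for all sets, and what the optimal factor is.

We answer all three questions. In every dimension, the optimal factor is
$$\min\{1,2/\alpha\}$$
(Theorems 3.6 and 4.2). Thus every Borel set is $C^2$-diffeomorphic to a Salem set, and this fails for every $\alpha>2$.

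The idea behind the factor $2$ comes from the work of Dexheimer and Strauch [3] on kinetic diffusions, which builds on [2]. They consider a particle whose velocity is driven by Brownian motion, and observables localised at scale $h_1$ in position and $h_2$ in velocity. In dimension at least two, their Proposition 3.1 amounts to a correlation time of order $h_1/h_2$. For $h_2\approx1$, this is far shorter than the time $h_1^{2/3}$ which the noise needs to displace the position by $h_1$. The gain comes from integrating the transition density over the velocity. A Bernstein inequality over blocks and a discretisation then turn the variance bound into a uniform estimate.

In our setting, the position is the value of a random map $f$ and the velocity is its derivative. Heuristically, let $\mu$ be an $s$-dimensional measure and let $f$ be of class $C^\alpha$. Then $\int e^{i\xi\cdot f}d\mu$ splits into cubes of side $\tau=|\xi|^{-1/\alpha}$ with independent phases. Bounding each contribution by its mass gives a variance of order $\tau^s$, and hence Ekström's exponent. Averaging over the derivative shows that points decorrelate already at distance $|\xi|^{-1}$, which reduces the variance to $|\xi|^{-s}$. Bernstein's inequality then suggests the bound $|\xi|^{-s/2}+\tau^s$, whose two terms balance at $\alpha=2$.

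The obstacle is that many cubes share nearly the same derivative. The variance is therefore random, and it has to be small for all $\xi$ at once. We control it by a further Bernstein inequality at each coarser scale. Scale-by-scale concentration arguments are familiar from random Cantor measures [13, 20], and averaging over slopes also underlies Kaufman's proof of the projection theorem [9].

Section 2 introduces the random map and our assumptions. Section 3 contains the variance bounds (Section 3.1), the resulting decay rate (Section 3.2) and its consequences for Salem sets (Section 3.3). Optimality is the subject of Section 4. The proofs for Sections 3 and 4 are collected in two appendices.

## 2 Preliminaries

For real $\alpha\ge1$, a map is of class $C^\alpha$ if it has continuous derivatives up to order $\lfloor\alpha\rfloor$ and, for non-integer $\alpha$, those of top order are locally Hölder continuous with exponent $\alpha-\lfloor\alpha\rfloor$. We write $\|\cdot\|_{C^\alpha}$ for the corresponding global norm.

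Fix $n,m\ge1$ and $\alpha\ge2$. Let $\varphi\in C_c^\infty((-1,2)^n)$ equal $1$ on $[0,1]^n$, and put $\varphi_0=\varphi$ and $\varphi_l(u)=u_l\varphi(u)$ for $1\le l\le n$. Let $\zeta_{j,k,l}$, for $j\in\mathbb N_0$, $k\in\mathbb Z^n$ and $0\le l\le n$, be independent standard Gaussian vectors in $\mathbb R^m$. Define $g=\sum_{j\ge0}g_j$, where
$$g_j(x):=\sum_{k\in\mathbb Z^n}a_{j,k}\sum_{l=0}^n\zeta_{j,k,l}\,\varphi_l(2^jx-k),\qquad a_{j,k}:=\frac{2^{-j\alpha}}{(1+j)^2(1+2^{-j}|k|)}.\tag{2.1}$$
On the dyadic cube $2^{-j}(k+[0,1)^n)$, the coefficient with $l=0$ perturbs the value of the map, and those with $l\geq1$ perturb its derivative. We work under two assumptions.

- $(\mathscr A_1)$ $\mu$ is a compactly supported probability measure on $\mathbb R^n$, and there is $s\in(0,n]$ such that $\mu(B(x,r))\lesssim r^s$ for all $x$ and all $r>0$.
- $(\mathscr A_2)$ $f=f_0+\varepsilon g$, where $\varepsilon>0$ and $f_0\colon\mathbb R^n\to\mathbb R^m$ is a deterministic Borel map that is bounded on $\operatorname{supp}\mu$.

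Together they are denoted by $\mathscr A$. By Frostman's lemma [14, Theorem 8.8], every Borel set $E$ with $\dim_HE>s>0$ contains the support of a measure satisfying $(\mathscr A_1)$.

**Lemma 2.1.** *Almost surely, $g$ is of class $C^\alpha$ and $\|g\|_{C^\alpha}<\infty$.*

*Proof.* By Gaussian tail bounds and the Borel–Cantelli lemma, there is an almost surely finite $\Lambda$ such that $|\zeta_{j,k,l}|^2\le\Lambda^2\log(2+j+|k|)$ for all indices. The logarithm is at most $C(1+j)(1+2^{-j}|k|)$. For fixed $j$, the supports in (2.1) have bounded overlap, so
$$\|g_j\|_{C^\alpha}\le C2^{j\alpha}\sup_{k,l}a_{j,k}|\zeta_{j,k,l}|\le C\Lambda(1+j)^{-3/2}.$$
This is summable in $j$. ∎

**Further notation.** Let $\mathcal D_j$ be the finite family of cubes $2^{-j}(k+[0,1)^n)$ of positive $\mu$-measure; we call $k$ the index of the cube. Since $\mu$ has compact support, there is $c_0>0$ such that
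$$\varepsilon a_{j,k}\ge a_j:=c_0\,2^{-j\alpha}(1+j)^{-2}$$
for all $j$ and all indices $k$ of cubes in $\mathcal D_j$. The letters $c,C$ and the symbol $\lesssim$ refer to positive constants that may vary between occurrences and never depend on the frequency or the scale.

## 3 Fourier decay of random images

Our object of study is the Fourier transform of the image measure,
$$S(\xi):=\widehat{f_*\mu}(\xi)=\int e^{i\xi\cdot f(x)}\,\mu(dx),\qquad\xi\in\mathbb R^m.$$
Given $\xi$, let $J$ be the largest integer with $a_J|\xi|\ge\log|\xi|$. We take $|\xi|$ so large that $\log|\xi|\geq1$, $J\ge2$ and $2^J\le|\xi|$. Maximality of $J$ gives
$$J\lesssim\log|\xi|,\qquad 2^{-J}\lesssim\big(|\xi|^{-1}\log^3|\xi|\big)^{1/\alpha}.\tag{3.1}$$
We decompose $S(\xi)=\sum_{Q\in\mathcal D_J}S_Q$, where $S_Q:=\int_Qe^{i\xi\cdot f}d\mu$. The scales are revealed successively through the $\sigma$-fields
$$\mathcal G_j:=\sigma(\zeta_{i,k,l}:\ i<j\text{ or }i>J),\qquad0\le j\le J.$$

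### 3.1 Variance bounds

The first result is our counterpart of the variance bound in [3].

**Proposition 3.1.** *Assume $\mathscr A$. For $Q\in\mathcal D_J$ and $0\le j\le J$,*
$$\mathbb E\big[|S_Q|^2\mid\mathcal G_j\big]\le C\mu(Q)\big(2^ja_j|\xi|\big)^{-s}.\tag{3.2}$$
*Moreover,*
$$\big|\mathbb E[S_Q\mid\mathcal G_J]\big|\le\mu(Q)\exp\big(-\tfrac12\log^2|\xi|\big).\tag{3.3}$$

Here $2^ja_j$ is the uncertainty left in the derivative of $f$ once the scales below $j$ are known. It plays the role of the velocity bandwidth $h_2$.

Bernstein's inequality for $S(\xi)$ involves the terminal value of the nonnegative martingale
$$V_j:=\sum_{Q\in\mathcal D_J}\mathbb E\big[|S_Q|^2\mid\mathcal G_j\big],\qquad0\le j\le J.$$
The trivial bound is $V_J\le\sum_Q\mu(Q)^2\lesssim2^{-Js}$. With high probability, it can essentially be squared.

**Proposition 3.2.** *Assume $\mathscr A$. Then, for all $u\ge1$,*
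$$\mathbb P\big(V_J>CuJ\,4^{-Js}\big)\le e^{1-u}.$$

### 3.2 Rate of decay

Proposition 3.2 leads to a deviation inequality at each frequency and, after discretisation, to a uniform bound.

**Proposition 3.3.** *Assume $\mathscr A$. For all sufficiently large $|\xi|$ and all $u\ge1$,*
$$\mathbb P\big(|S(\xi)|>Cu\sqrt J\,2^{-Js}\big)\le7e^{-u}.$$

**Theorem 3.4.** *Assume $\mathscr A$. Almost surely, there is a finite $\Lambda$ such that*
$$\big|\widehat{f_*\mu}(\xi)\big|\le\Lambda\,|\xi|^{-s/\alpha}(\log|\xi|)^{3/2+3s/\alpha}\qquad\text{for all }|\xi|\ge2.$$

**Remark 3.5.** (a) By (3.2), a cube of $\mathcal D_j$ contributes at most $C(4^ja_j|\xi|)^{-s}$ to $V_j$. For $\alpha=2$, this has the same order at all scales, up to logarithms. For $\alpha>2$, the finest scale dominates.

(b) The law of $g$ does not depend on $\mu$, and no regularity of $f_0$ is needed.

(c) We have not tried to optimise the power of the logarithm.

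### 3.3 Salem sets

Taking $f_0=\mathrm{id}$ gives our main result.

**Theorem 3.6.** *Let $n\ge1$, $\alpha\ge1$ and $\eta>0$. For every Borel set $E\subset\mathbb R^n$, there is a $C^\alpha$ diffeomorphism $f$ of $\mathbb R^n$ with $\|f-\mathrm{id}\|_{C^\alpha}<\eta$ and*
$$\dim_Ff(E)\ge\min\{1,2/\alpha\}\dim_HE.$$
*In particular, every Borel set is mapped onto a Salem set by a $C^2$ diffeomorphism.*

Smooth hypersurfaces with nonvanishing Gaussian curvature are Salem sets, but smooth submanifolds of high codimension never are (see Proposition 4.3). This obstruction disappears at regularity $C^2$.

**Corollary 3.7.** *Let $M\subset\mathbb R^n$ be a compact $C^2$ submanifold of dimension $k$, where $1\le k<n$. There are $C^2$ diffeomorphisms $f$, arbitrarily $C^2$-close to the identity, such that $f(M)$ is a Salem set and its surface measure $\sigma$ satisfies*
$$\|\widehat{h\sigma}\|_{L^q(\mathbb R^n)}\le C_q\|h\|_{L^2(\sigma)}\qquad\text{for all }q>\frac{4n-2k}{k}.\tag{3.4}$$
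*No $k$-dimensional $C^2$ submanifold satisfies this inequality for any $q<(4n-2k)/k$.*

The method also applies to the processes from which it originates. It gives a version of Kahane's theorem for differentiable paths.

**Corollary 3.8.** *Let $b\colon\mathbb R^{2d}\to\mathbb R^d$ be measurable and locally bounded, and let $(X,Y)$ be a non-explosive weak solution of*
$$dX_t=Y_t\,dt,\qquad dY_t=b(X_t,Y_t)\,dt+dW_t,$$
*where $W$ is a $d$-dimensional Brownian motion. For every Borel set $E\subset[0,\infty)$, almost surely,*
$$\dim_FX(E)=\dim_HX(E)=\dim_HE.$$

## 4 Optimality

We now show that Theorem 3.6 cannot be improved. Throughout this section, $D:=\lceil\alpha\rceil-1$ denotes the largest integer strictly below $\alpha$.

### 4.1 Subsets of the line

On the line, the obstruction is arithmetic. We use sets built from short arithmetic progressions, on which every polynomial phase of degree $D$ can be brought into resonance.

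**Proposition 4.1.** *Let $\alpha>2$, $P:=D(D+1)/2$ and $0<s<1/(2P)$. There is a compact set $E\subset\mathbb R$ with $\dim_HE=s$ and the following property. If $E$ is regarded as a subset of the first coordinate axis of $\mathbb R^n$, $n\ge1$, then every $C^\alpha$ diffeomorphism $f$ of $\mathbb R^n$ satisfies*
$$\dim_Ff(E)\le\frac{2s}{\alpha(1-sP)}.$$

Letting $s\to0$ identifies the optimal factor.

**Theorem 4.2.** *Let $n\ge1$ and $\alpha\ge1$. The largest number $\gamma$ such that every Borel set $E\subset\mathbb R^n$ admits a $C^\alpha$ diffeomorphism $f$ with $\dim_Ff(E)\ge\gamma\dim_HE$ is $\gamma=\min\{1,2/\alpha\}$. Every Borel subset of $\mathbb R^n$ is $C^\alpha$-diffeomorphic to a Salem set if and only if $\alpha\le2$.*

### 4.2 Sets of high codimension

In high codimension, a Knapp-type argument, which is standard for smooth manifolds, shows that the bound of Theorem 3.6 is attained exactly. We write $\underline{\dim}_B$ for the lower box dimension.

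**Proposition 4.3.** *Let $\alpha\geq2$, let $E\subset\mathbb R^k$ be compact, and let $n\ge\binom{k+D}{D}$. If $F\colon\mathbb R^k\to\mathbb R^n$ is of class $C^\alpha$ and bi-Lipschitz on $E$, then $\dim_FF(E)\le(2/\alpha)\,\underline{\dim}_BE$.*

By a $C^\alpha$ arc we mean the image of $[0,1]$ under an injective $C^\alpha$ map with nonvanishing derivative.

**Corollary 4.4.** *For $n\ge2$ and $\alpha\ge2$, the largest Fourier dimension of a $C^\alpha$ arc in $\mathbb R^n$ is $2/\min\{\alpha,n\}$.*

**Remark 4.5.** (a) The following table compares the guaranteed ratios $\dim_Ff(E)/\dim_HE$.

| | ambient dimension | ratio | Salem image for all $E$ |
|---|---|---|---|
| Ekström [4] | $n=1$ | $1/\alpha$ | $\alpha=1$ |
| Theorems 3.6 and 4.2 | all $n$ | $\min\{1,2/\alpha\}$, optimal | exactly $\alpha\le2$ |

(b) For $s<1/16$, the choice $\alpha=s^{-1/2}/2$ in Proposition 4.1 gives $sP<1/4$. We obtain a set of dimension $s$ all of whose $C^\infty$-diffeomorphic images have Fourier dimension at most $6s^{3/2}$.

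(c) For $\alpha>2$ and small $n$, we do not determine the best bound for each *fixed* value of $\dim_HE$. In particular, we do not know whether subsets of the line with dimension close to one always have smoother Salem images.

## Appendix A Proofs for Section 3

We use the following form of Bernstein's inequality for partly dependent variables; compare Janson [7].

**Lemma A.1.** *Let $(U_i)$ be a finite family of real random variables that splits into $K$ classes, each consisting of independent variables.*

*(a) If $|U_i-\mathbb EU_i|\le\beta$ for all $i$ and $|\theta|\le1/(K\beta)$, then*
$$\mathbb E\exp\Big(\theta\sum_i(U_i-\mathbb EU_i)\Big)\le\exp\Big(K\theta^2\sum_i\operatorname{Var}U_i\Big).$$

*(b) If $0\le U_i\le\beta$ for all $i$ and $0\le\theta\le1/(K\beta)$, then*
$$\mathbb E\exp\Big(\theta\sum_iU_i\Big)\le\exp\Big(\theta(1+K\theta\beta)\sum_i\mathbb EU_i\Big).$$

*Proof.* Since $e^x\le1+x+x^2$ for $|x|\le1$, we have
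$$\mathbb Ee^{K\theta(U_i-\mathbb EU_i)}\le e^{K^2\theta^2\operatorname{Var}U_i}.$$
Hölder's inequality across the classes and independence within them give (a). Part (b) follows from (a) and $\operatorname{Var}U_i\le\beta\,\mathbb EU_i$. ∎

The lemma will be applied conditionally, with $K=3^n$, on the basis of the following observation.

**Locality.** On the cube of $\mathcal D_j$ with index $k$, the function $g_j$ involves only the vectors $\zeta_{j,k',l}$ with $|k'-k|_\infty\le1$. Distinct cubes whose indices are congruent modulo $3$ therefore involve disjoint sets of vectors of scale $j$.

*Proof of Proposition 3.1.* Let $k$ be the index of the cube of $\mathcal D_j$ containing $Q$. For $x,y\in Q$, both $2^jx-k$ and $2^jy-k$ lie in $[0,1)^n$, where $\varphi=1$. Hence
$$\xi\cdot(f(x)-f(y))=\varepsilon a_{j,k}2^j\sum_{l=1}^n(\xi\cdot\zeta_{j,k,l})(x_l-y_l)+Z,$$
where $Z$ does not involve $\zeta_{j,k,1},\dots,\zeta_{j,k,n}$. The first term is a centred Gaussian variable, independent of $\sigma(Z,\mathcal G_j)$. Its variance is at least $w^2|x-y|^2$, where $w:=2^ja_j|\xi|$. Consequently,
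$$\mathbb E\big[|S_Q|^2\mid\mathcal G_j\big]\le\int_Q\int_Qe^{-w^2|x-y|^2/2}\,\mu(dy)\,\mu(dx).$$
By $(\mathscr A_1)$, the inner integral is at most
$$\int_0^\infty ue^{-u^2/2}\mu(B(x,u/w))\,du\le Cw^{-s}.$$
This proves (3.2).

Now let $k$ be the index of $Q$ itself. For $x\in Q$, the phase $\xi\cdot f(x)$ contains the summand $\varepsilon a_{J,k}\,\xi\cdot\zeta_{J,k,0}$. It is independent of the remaining terms and of $\mathcal G_J$, and its variance is at least $a_J^2|\xi|^2\ge\log^2|\xi|$. This gives (3.3). ∎

*Proof of Proposition 3.2.* Since $\alpha\ge2$, the sequence $4^ja_j$ is nonincreasing. Therefore
$$4^ja_j|\xi|\ge4^Ja_J|\xi|\ge4^J,\qquad0\le j\le J.\tag{A.1}$$
For $j<J$ and $R\in\mathcal D_j$, put
$$U_R:=\sum_{Q\in\mathcal D_J,\ Q\subset R}\mathbb E\big[|S_Q|^2\mid\mathcal G_{j+1}\big].$$
Then $\sum_{R\in\mathcal D_j}U_R=V_{j+1}$ and $\sum_{R\in\mathcal D_j}\mathbb E[U_R\mid\mathcal G_j]=V_j$. Combining (3.2), the bound $\mu(R)\lesssim2^{-js}$ and (A.1), we find
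$$0\le U_R\lesssim\big(4^{j+1}a_{j+1}|\xi|\big)^{-s}\le4^{-Js}.$$
Likewise, $V_0\lesssim(a_0|\xi|)^{-s}\le4^{-Js}$. We can thus fix $B=C4^{-Js}$ such that
$$U_R\le B,\qquad V_0\le B,\qquad\mu(Q)^2\le B\quad(Q\in\mathcal D_J).\tag{A.2}$$

The variable $U_R$ is a function of $\mathcal G_j$-measurable variables and of the vectors of scale $j$ that enter $g_j$ on $R$. By locality, the family $(U_R)_{R\in\mathcal D_j}$ splits into $K$ classes of variables that are conditionally independent given $\mathcal G_j$. Define
$$\theta_j:=\frac{(1+1/J)^{J-j}}{eKJB}\le\frac1{KJB},\qquad0\le j\le J.$$
Lemma A.1(b) yields
$$\mathbb E\big[e^{\theta_{j+1}V_{j+1}}\mid\mathcal G_j\big]\le e^{\theta_{j+1}(1+1/J)V_j}=e^{\theta_jV_j}.$$
Iterating, we obtain $\mathbb Ee^{\theta_JV_J}\le\mathbb Ee^{\theta_0V_0}\le e$. By Markov's inequality,
$$\mathbb P(V_J>eKJBu)\le e^{1-u},\tag{A.3}$$
which is the assertion. ∎

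*Proof of Proposition 3.3.* Let $\Sigma$ be one of the four real variables $\pm\operatorname{Re}T$, $\pm\operatorname{Im}T$, where $T:=S(\xi)-\mathbb E[S(\xi)\mid\mathcal G_J]$. Given $\mathcal G_J$, it is a sum of centred variables indexed by $\mathcal D_J$. These are bounded by $2\sqrt B$ because of (A.2), and their conditional variances sum to at most $V_J$. By locality, they split into $K$ conditionally independent classes.

Put $\theta:=1/(K\sqrt{eJB})$. Since $J\ge2$, we have $\theta\le1/(2K\sqrt B)$. On the $\mathcal G_J$-measurable event $\{V_J\le eKJBu\}$, Lemma A.1(a) gives
$$\mathbb E[e^{\theta\Sigma}\mid\mathcal G_J]\le e^{K\theta^2V_J}\le e^u,$$
and hence $\mathbb P(\Sigma>2u/\theta\mid\mathcal G_J)\le e^{-u}$. Together with (A.3), this shows that
$$\mathbb P(|T|>4u/\theta)\le4e^{-u}+e^{1-u}\le7e^{-u}.$$
Here $1/\theta\lesssim\sqrt J\,2^{-Js}$. Finally, (3.3) and $2^J\le|\xi|$ imply $|\mathbb E[S(\xi)\mid\mathcal G_J]|\le2^{-Js}$ for large $|\xi|$. ∎

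*Proof of Theorem 3.4.* For each large integer $p$, choose a $2^{-pn}$-net $\Xi_p$ in the annulus $\{2^p\le|\xi|<2^{p+1}\}$ with at most $C2^{pm(n+1)}$ points. Apply Proposition 3.3 at each point of $\Xi_p$ with $u=pm(n+1)$. The probability that the bound fails somewhere on $\Xi_p$ is at most $C(2/e)^{pm(n+1)}$, which is summable in $p$. By the Borel–Cantelli lemma and (3.1), almost surely, for all large $p$ and all $\xi\in\Xi_p$,
$$|S(\xi)|\le C|\xi|^{-s/\alpha}(\log|\xi|)^{3/2+3s/\alpha}.$$
The function $S$ is Lipschitz continuous with constant $\sup_{\operatorname{supp}\mu}|f|$, which is almost surely finite by Lemma 2.1. Since $s/\alpha\le n$, the estimate extends to the whole annulus with a random constant. The remaining frequencies form a bounded set, on which we use $|S|\le1$. ∎

*Proof of Theorem 3.6.* The case $\alpha<2$ follows from the case $\alpha=2$. We may therefore assume $\alpha\ge2$, and also $\dim_HE>0$. Choose $s_i\uparrow\dim_HE$ and measures $\mu_i$ supported in $E$ that satisfy $(\mathscr A_1)$ with exponent $s_i$. Take $m=n$ and $f_0=\mathrm{id}$.

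Almost surely, $\|g\|_{C^\alpha}<\infty$ and the conclusion of Theorem 3.4 holds for all $\mu_i$ and all rational $\varepsilon>0$. Fix such a realisation. Then choose a rational $\varepsilon$ with $\varepsilon\|g\|_{C^\alpha}<\eta$ and $\varepsilon\operatorname{Lip}(g)<1$. By the contraction principle and the inverse function theorem, $f=\mathrm{id}+\varepsilon g$ is a bi-Lipschitz $C^\alpha$ diffeomorphism.

The measure $f_*\mu_i$ has compact support in $f(E)$, so $\dim_Ff(E)\ge2s_i/\alpha$ for every $i$. For $\alpha=2$, we conclude that
$$\dim_HE\le\dim_Ff(E)\le\dim_Hf(E)=\dim_HE.\qquad∎$$

*Proof of Corollary 3.7.* Apply the preceding proof with $\alpha=2$ to the normalised surface measure $\mu$ of $M$, for which $s=k$. Then $f(M)$ is a Salem set. The measure $\nu=f_*\mu$ is comparable to $\sigma$. It satisfies $\nu(B(y,r))\lesssim r^k$ and $|\hat\nu(\xi)|\lesssim|\xi|^{-t/2}$ for every $t\in(0,k)$. The restriction theorem of Mockenhaupt [17] and Mitsis [16] states that these two bounds imply
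$$\|\widehat{h\nu}\|_{L^q}\lesssim\|h\|_{L^2(\nu)}\qquad\text{for }q>2+4(n-k)/t.$$
Letting $t\uparrow k$ gives (3.4).

The converse is Knapp's example. A cap of radius $r$ on a $C^2$ submanifold lies in a box with $k$ sides of order $r$ and $n-k$ sides of order $r^2$. If $h$ is its indicator function, then $|\widehat{h\sigma}|\gtrsim r^k$ on a dual box of volume $\asymp r^{-(2n-k)}$. The inequality in (3.4) thus forces $r^{k-(2n-k)/q}\lesssim r^{k/2}$ as $r\to0$, that is, $q\ge(4n-2k)/k$. ∎

*Proof of Corollary 3.8.* The paths of $X$ are locally Lipschitz, so $\dim_FX(E)\le\dim_HX(E)\le\dim_HE$. By Frostman's lemma, it suffices to show that $X_*\mu$ almost surely obeys the bound of Theorem 3.4 with $\alpha=2$, whenever $\mu$ satisfies $(\mathscr A_1)$ and has support in $(0,\infty)$.

This is a Borel property of the path on a bounded time interval. We condition on the initial value and apply Girsanov's theorem up to the exit times of $(X,Y)$ from large balls. This reduces the claim to the case $b=0$, where
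$$X_t=x+ty+\int_0^tW_u\,du.$$
By Brownian scaling, we may also assume that $\operatorname{supp}\mu\subset[2,\infty)$.

Consider (2.1) with $n=1$, $m=d$ and $\alpha=2$. For $\iota=(j,k,l)$ with $k\ge1$, put $e_\iota:=a_{j,k}\varphi_l(2^j\cdot-k)$. These functions are supported in $(0,\infty)$, and the terms of (2.1) with $k\le0$ vanish on $[2,\infty)$. For fixed $j$ and any square-summable sequence $(v_\iota)$, bounded overlap gives
$$\Big\|\sum_{k,l}v_{j,k,l}\,e''_{j,k,l}\Big\|_{L^2}\le C2^{-j/2}\|v\|_{\ell^2}.$$
Hence, for small $\varepsilon$, the operator $Av:=\varepsilon\sum_\iota v_\iota e_\iota''$ from $\ell^2$ to $L^2(0,\infty)$ has norm at most one.

Let $\omega$ be an $\mathbb R^d$-valued white noise on $(0,\infty)$, independent of the $\zeta_\iota$. Computing covariances shows that
$$\tilde\omega(h):=\sum_\iota(A^*h)_\iota\,\zeta_\iota+\omega\big((I-AA^*)^{1/2}h\big)$$
is again a white noise. For $h_t:=(t-\cdot)_+$, the process $\tilde\omega(h_t)$ therefore has the law of $\int_0^tW_u\,du$. Integration by parts gives $(A^*h_t)_\iota=\varepsilon e_\iota(t)$.

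On $[2,\infty)$, we have thus represented $X$ in law as $f_0+\varepsilon g$, with $f_0$ independent of $g$. The process $f_0$ has a continuous version by Kolmogorov's criterion. Conditioning on $f_0$ and applying Theorem 3.4 finishes the proof. ∎

## Appendix B Proofs for Section 4

Both upper bounds rely on the fact that a measure with Fourier decay gives little mass to a ball in which its support is resonant.

**Lemma B.1.** *Let $\nu$ be a probability measure on $\mathbb R^n$ with $|\hat\nu(\xi)|\lesssim|\xi|^{-t/2}$, and let $\kappa>0$. Suppose that $|\xi|\ge1$, $r|\xi|\ge|\xi|^\kappa$, and*
$$\cos(\xi\cdot(y-y_0))\ge\tfrac12\quad\text{for all }y\in\operatorname{supp}\nu\text{ with }|y-y_0|\le2r.$$
*Then $\nu(\{y:|y-y_0|\le r\})\le C|\xi|^{-t/2}$, where $C$ does not depend on $y_0$, $r$ or $\xi$.*

*Proof.* Let $\psi\colon\mathbb R^n\to[0,1]$ be smooth, equal to one on the closed unit ball and supported in $B(0,2)$. By Fourier inversion,
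$$\tfrac12\nu(\{|y-y_0|\le r\})\le\Big|\int\psi\Big(\frac{y-y_0}r\Big)e^{i\xi\cdot(y-y_0)}\nu(dy)\Big|\le\int|\hat\psi(z)|\,|\hat\nu(\xi-z/r)|\,dz.$$
The region $|z|\le r|\xi|/2$ contributes at most $C|\xi|^{-t/2}$. Its complement contributes at most $C_N(r|\xi|)^{-N}\le C_N|\xi|^{-\kappa N}$, for any $N$. ∎

*Proof of Proposition 4.1.*

**Construction.** Let $\delta_0=1$. For $l\ge1$, choose $\delta_l\le\delta_{l-1}^{\,l}$ and put
$$r_l:=\delta_l^{1/\alpha},\quad\varrho_l:=r_l^s,\quad N_l:=\lfloor\delta_{l-1}/\varrho_l\rfloor,\quad M_l:=\lfloor(r_l/\delta_l)^s\rfloor,\quad h_l:=r_l/M_l.$$
We take $\delta_l$ so small that $N_l,M_l\ge2$, $r_l\le\varrho_l/2$ and $\delta_l\le h_l/2$.

Start from $E_0=[0,1]$. To pass from $E_{l-1}$ to $E_l$, perform two steps.

1. Replace each interval $[x,x+\delta_{l-1}]$ by the *blocks* $[x+i\varrho_l,\,x+i\varrho_l+r_l]$, $0\le i<N_l$.
2. Replace each block $[x_0,x_0+r_l]$ by the intervals $[x_0+ih_l,\,x_0+ih_l+\delta_l]$, $0\le i<M_l$.

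Let $E:=\bigcap_lE_l$. Distinct blocks of stage $l$ are at least $\varrho_l/2$ apart, and distinct intervals of $E_l$ are at least $h_l/2$ apart.

**Hausdorff dimension.** The set $E_{l-1}$ consists of between $1$ and $1/\delta_{l-1}$ intervals. The number $\mathcal N_l$ of blocks of stage $l$ therefore satisfies
$$\tfrac12\delta_{l-1}r_l^{-s}\le\mathcal N_l\le r_l^{-s}.\tag{B.1}$$
Thus $\mathcal N_l=r_l^{-s+o(1)}$, and $E_l$ consists of $\mathcal N_lM_l=\delta_l^{-s+o(1)}$ intervals. This gives $\dim_HE\le s$.

For the converse we use [5, Example 4.6]. It states that if, at step $p$ of a Cantor construction, each interval is replaced by $m_p\ge2$ intervals with gaps of at least $\epsilon_p$, and $(\epsilon_p)$ is decreasing, then
$$\dim_HE\ge\liminf_{p\to\infty}\frac{\log(m_1\cdots m_{p-1})}{-\log(m_p\epsilon_p)}.$$
For our two alternating steps, the quotients are
$$\frac{\log(\mathcal N_{l-1}M_{l-1})}{-\log(N_l\varrho_l/2)}\qquad\text{and}\qquad\frac{\log\mathcal N_l}{-\log(r_l/2)}.$$
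Since $N_l\varrho_l\asymp\delta_{l-1}$, both tend to $s$.

**Fourier dimension.** Let $F$ be the restriction of $f$ to the first coordinate axis. It is $L$-bi-Lipschitz on $[0,1]$ for some $L\geq1$. Let $\nu$ be a probability measure on $F(E)$ with $|\hat\nu(\xi)|\lesssim|\xi|^{-t/2}$. Fix a large $l$ and omit it from the notation.

By (B.1), some block $I=[x_0,x_0+r]$ satisfies $\nu(F(I))\ge r^s$. Put $y_0:=F(x_0)$, so that $F(I)$ lies in the closed ball of radius $Lr$ around $y_0$.

Suppose that $x\in E$ and $|F(x)-y_0|\le2Lr$. Then $|x-x_0|\le2L^2r<\varrho/2$, and so $x\in I$. Hence $x=x_0+ih+v$ with $0\le i<M$ and $0\le v\le\delta$. Since $r^\alpha=\delta$, Taylor's formula for the first component of $F$ gives
$$F_1(x)-F_1(x_0)=\sum_{j=1}^Dc_jh^ji^j+O(\delta),\tag{B.2}$$
where $c_j:=F_1^{(j)}(x_0)/j!$ and the implied constant depends only on $F$.

Let $\lambda:=c\,\delta^{-1}M^{-P}$, with $c>0$ to be fixed. By Dirichlet's box principle, there is an integer $q$ with $1\le q\le(12D)^DM^P$ and
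$$\operatorname{dist}(q\lambda c_jh^j,\mathbb Z)\le\frac1{12DM^j},\qquad1\le j\le D.$$
After multiplication by $q\lambda$, the sum in (B.2) is within $1/12$ of an integer. The error term becomes at most $1/12$ if $c$ is small enough, independently of $l$. The frequency $\xi:=(2\pi q\lambda,0,\dots,0)$ therefore satisfies $\cos(\xi\cdot(F(x)-y_0))\ge1/2$ for all the points $x$ under consideration.

Because $M\le\delta^{-s}$, we have
$$\delta^{-(1-sP)}\lesssim|\xi|\lesssim\delta^{-1}.$$
Since $sP+1/\alpha<1$, it follows that $Lr|\xi|\ge|\xi|^\kappa$ for a fixed $\kappa>0$ and all large $l$. Lemma B.1, applied with radius $Lr$, yields
$$\delta^{s/\alpha}=r^s\lesssim|\xi|^{-t/2}\lesssim\delta^{(1-sP)t/2}.$$
Letting $l\to\infty$, we obtain $t\le2s/(\alpha(1-sP))$. ∎

*Proof of Theorem 4.2.* The value $\min\{1,2/\alpha\}$ is admissible by Theorem 3.6. No $\gamma>1$ is admissible, because $\dim_Ff(E)\le\dim_HE$. Let $\alpha>2$ and $\gamma>2/\alpha$. For sufficiently small $s$, the bound in Proposition 4.1 is strictly less than $\gamma s$, so $\gamma$ is not admissible. The case $\gamma=1$ gives a compact set none of whose $C^\alpha$-diffeomorphic images is a Salem set. ∎

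*Proof of Proposition 4.3.* Let $L$ be a bi-Lipschitz constant of $F$ on $E$, and let $\nu$ be a probability measure on $F(E)$ with $|\hat\nu(\xi)|\lesssim|\xi|^{-t/2}$. Cover $E$ by the minimal number $\mathcal N(\delta)$ of subsets of diameter at most $\delta$, which we may take to be closed. The image of one of them has $\nu$-measure at least $1/\mathcal N(\delta)$. Let $x_0$ be a point of this subset.

The partial derivatives of $F$ at $x_0$ of orders $1,\dots,D$ form a family of $\binom{k+D}D-1<n$ vectors. Choose a unit vector $v$ orthogonal to all of them. If $x\in E$ and $|F(x)-F(x_0)|\le2L\delta$, then $|x-x_0|\le2L^2\delta$, and Taylor's formula gives
$$|v\cdot(F(x)-F(x_0))|\le C\delta^\alpha.$$
For small $c$ and $\delta$, Lemma B.1 thus applies with $y_0=F(x_0)$, $r=L\delta$ and $\xi=c\delta^{-\alpha}v$. It gives $1/\mathcal N(\delta)\lesssim\delta^{\alpha t/2}$. Letting $\delta\to0$, we find $t\le(2/\alpha)\,\underline{\dim}_BE$. ∎

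*Proof of Corollary 4.4.* The upper bound follows from Proposition 4.3 with $k=1$ and $\min\{\alpha,n\}$ in place of $\alpha$. For $\alpha\le n$, it is attained by applying Theorem 3.6 to a segment. For $\alpha>n$, it is attained by the moment curve $u\mapsto(u,u^2,\dots,u^n)$. Indeed, by van der Corput's lemma, smooth compactly supported densities on this curve have Fourier transforms of order $O(|\xi|^{-1/n})$; see [21, Chapter VIII]. ∎

For further background on the Fourier dimension and on Salem properties of Gaussian images, see [6] and [12], respectively.
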